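\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\e}{\varepsilon}
\newcommand{\St}{\mathcal{S}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\rn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\cv}[1]{[\![#1]\!]}

\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

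\begin{document}

\title[3D Yang--Mills Langevin dynamic in infinite volume]{3D Yang--Mills Langevin dynamic in infinite volume.\\ Uniform estimates and a Yang--Mills measure on $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a compact semisimple structure group we prove estimates for the gauge covariant 3D Yang--Mills Langevin dynamic which are uniform in the size of the torus, in the initial condition and in time. They bound all moments of the curvature regularized by the Yang--Mills flow, with the sharp power of the flow time. We deduce that the dynamic has an infinite volume limit which is global in time, and that its invariant measures on tori have thermodynamic limit points. These are non--trivial translation invariant probability measures on a space of gauge orbits over $\R^3$. Time averages of the dynamic on $\R^3$ give measures invariant under all Euclidean motions. The coupling constant is arbitrary and no mass term is added.
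\end{abstract}

\keywords{Yang--Mills measure, stochastic quantization, infinite volume limit}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{3D Euclidean Yang--Mills measure and the infinite volume problem}

A Euclidean Yang--Mills theory should be a probability measure on gauge classes of connections with formal density $\exp(-\|F_A\|_{L_2}^2)$. To construct it one has to remove an ultraviolet cutoff and to pass to infinite volume. Jaffe and Witten \cite{JW} single out the second limit as a difficulty of its own. In three dimensions the measure on the whole space has a further role: Sevostyanov \cite{S} proposed its Ornstein--Uhlenbeck operator as the quantized Hamiltonian of the Yang--Mills field on the Minkowski space. With this motivation he constructed in \cite{Sev} a model, with global weighted bounds, for the Langevin equation on $\R^3$, and named the construction of global solutions and of the measure as the central open problems.

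In the approach of Parisi and Wu \cite{PW} the measure is defined as an equilibrium of the Langevin dynamic. For $\Phi^4_3$ this programme has been carried out by means of a priori bounds \cite{MW,MoW,GuH} which rest on the cubic damping. The Yang--Mills action has no such coercivity. Chandra, Chevyrev, Hairer and Shen \cite{CCHS2,CCHS} constructed the dynamic on gauge orbits over $\T^2$ and $\T^3$, up to a possible explosion. Over $\T^2$ global results are due to Chevyrev and Shen \cite{CS1}, to Bringmann and Cao \cite{BC}, and to Bringmann, Cao, Hairer and Zhao \cite{BCHZ}, who constructed the non--abelian Yang--Mills--Higgs measure. In three dimensions one has Balaban's ultraviolet stability on the torus \cite{Bal} and the state spaces of \cite{CC,CCHS}. We know of no earlier estimate for the non--abelian 3D continuum dynamic which is uniform in the volume. The purpose of this paper is to prove such estimates and to pass to $\R^3$.

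\subsection{The Langevin equation and its infinite volume limit}

Let $\mathtt K$ be a compact connected simply connected Lie group. Every compact semisimple Lie algebra $\kk$ arises in this way. We fix any invariant scalar product on $\kk$, which amounts to fixing the coupling constant. The renormalized Langevin equation with the DeTurck term is
\begin{equation}\label{Lang}
(\partial_t-\Delta)A_i=Q(A,A)_i+[A_j,[A_j,A_i]]+C^\rho A_i+\xi_i^\rho,
\end{equation}
where $Q(A,B)_i=[A_j,2\partial_jB_i-\partial_iB_j]$ and $\xi^\rho$ is white noise mollified at scale $\rho$. We take the counter term $C^\rho$ of \cite{CCHS}, for which the limit $\rho\to0$ is gauge covariant. The equation in \cite{Sev} has an extra mass term. We omit it, since a finite change of $C^\rho$ destroys gauge covariance \cite{CS2}.

Let $\fa_t$ be the resulting Markov process on gauge orbits over a torus of side $L\geq1$. Following \cite{CG,CC,CCHS}, we observe an orbit through the Yang--Mills heat flow $\Phi_s$. Our main estimate, Theorem \ref{main}, is
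$$
\E|\nabla^jF(\Phi_s\fa_t)(x)|^p\leq C_{j,p}\,s^{-p(3+2j)/4},\qquad 0<s\leq1\leq t,
$$
with a constant independent of $L$, $t$, $x$ and of the initial condition. The exponent is sharp: $\E|F(\Phi_s\fa_t)(x)|^2\sim\dim\kk\,(8\pi s)^{-3/2}$ as $s\to0$, with the same uniformity. There are two consequences.
\begin{enumerate}
\item For every bounded initial condition on $\R^3$ the dynamic converges as $L\to\infty$, for all times and without passing to subsequences. Started from zero, its time averages have Euclidean invariant limit points (Theorem \ref{dyn}).
\item The invariant measures $\mu_L$ on tori are tight. Their limit points as $L\to\infty$ are translation invariant measures on gauge orbits over $\R^3$ with the same short distance behaviour (Theorem \ref{meas}). This is the sense in which we construct a Yang--Mills measure on $\R^3$.
\end{enumerate}
We do not prove uniqueness of these limit points, a mass gap, reflection positivity, agreement with lattice limits, or the Markov property of the limiting process.

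The proof is an induction over the volume. In the base case $L$ is at most a power of a large frequency $N$, and we show that fields of size $N$ decay. At this scale the noise is weak, so the field follows the Yang--Mills flow and loses energy unless it is close to a critical point. Every non--flat critical point on $\R^3$ with bounded curvature turns out to be unstable, and the noise drives the field away from it. The principle that noise repels the dynamic from Yang--Mills connections is used over $\T^2$ in \cite{BCHZ}. Our instability theorem combines a variation used by Stern \cite{St} with the unstable mode of Nielsen and Olesen \cite{NO}. The escape argument compares two trapped trajectories, as in \cite{Jin}, by logarithmic convexity \cite{AN}.

The base case alone cannot give uniform bounds, because a large torus always carries a large field somewhere. In the induction step we wait for a time $2/N$, cut a ball out of the configuration and paste it into a smaller torus. Near the centre the two evolutions agree up to an error smaller than any power of $N$. Both the waiting times and the errors are summable over dyadic $N$.

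Section \ref{loc} treats one short step of the dynamic and contains all the input from regularity structures. Section \ref{tools} collects the geometric tools. The induction is carried out in Section \ref{est}, and the limit $L\to\infty$ is taken in Section \ref{lim}.

\section{The Langevin dynamic at a small scale}\label{loc}

In this section we recall the local theory and make it quantitative for initial data of size $N$ on large tori.

\subsection{Notation and the local theory}

A torus $\T_L$ is the quotient of $\R^3$ by any rotated copy of $L\mathbb Z^3$. Fields on it are regarded as periodic fields on $\R^3$. We write $P_t=e^{t\Delta}$, $g\cdot A=\Ad_gA-dg\,g^{-1}$, $|F|^2=\sum_{i<j}|F_{ij}|^2$, and $\nabla$ for the covariant derivative. Put $J(A)=d_A^*F_A$ and let $\Hess_A$ be the derivative of $J$. Then $d_A^*J(A)=0$, and
\begin{equation}\label{H}
H_A:=\Hess_A+d_Ad_A^*=\nabla^*\nabla+2\mathcal R=2(d_A^*d_A+d_Ad_A^*)-\nabla^*\nabla,
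\end{equation}
where $(\mathcal Rv)_i=-[F_{ij},v_j]$. The Yang--Mills flow is $\partial_sA=-J(A)$. The DeTurck flow $\F_s$ is $\partial_sA=-J(A)-d_Ad^*A$, which is (\ref{Lang}) without its last two terms. For smooth $A$ let
$$
\cv{A}^2=\sup_x\sum_{j\leq10}|\nabla^jF_A(x)|^2 .
$$

Put $\mathcal Q_ta=P_ta\otimes\partial P_ta$. The state space $\St$ of \cite[Section 2]{CCHS} is the completion of smooth $1$--forms in the metric
$$
\|a-a'\|_{C^\eta}+\sup_{t<1}t^\delta\|\mathcal Q_ta-\mathcal Q_ta'\|_{C^\beta}+\sup_{t<1}\sup_{|I|<t^\theta}|I|^{-\alpha}\Big|\int_IP_t(a-a')\Big|,
$$
where $I$ runs over line segments, $\alpha<\frac12$ and $\theta>0$. The parameters may be taken close to their critical values. We fix $\kappa=10^{-4}$ and choose them so that
$$
-\tfrac12-\tfrac\kappa4<\eta<-\tfrac12,\qquad \tfrac45<\delta<1,\qquad -\tfrac\kappa2<\hat\beta:=\beta+2(1-\delta)<0 .
$$
Let $\Psi$ solve $(\partial_t-\Delta)\Psi=\xi$, $\Psi(0)=0$. The mollifier is non--anticipative and radial in space.

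\begin{theorem}[{\cite[Theorems 1.7, 1.9, Sections 2, 3, 7]{CCHS}}]\label{known}
(i) The process $\Psi$ is continuous in $\St$. The flow $\F_s$ is locally well posed on $\St$ and smooth for $s>0$. Write $a\sim a'$ if $\F_sa$ and $\F_sa'$ are gauge equivalent for small $s$. Then $g\cdot a\sim a$ for smooth $g$.

(ii) Let $C^\rho\in{\rm End}(\kk)$ be the BPHZ counter term plus a constant $\check C$. For $a\in\St$ the solutions of (\ref{Lang}) started at $a$ converge in probability to a process $A_a$, adapted to the noise at positive times, until $A_a$ leaves all bounded subsets of $\St$.

(iii) For a suitable $\check C$ there is a Markov transition function $\PP_t$ on $\St/\!\sim$, with a cemetery state added, such that $\PP_t(a,\cdot)$ dominates the law of the orbit of $A_a(t)$ on the event that $A_a$ exists up to time $t$.
\end{theorem}

In \cite{CCHS} one has $L=1$, and the general case follows by rescaling the scalar product on $\kk$. The constant $\check C$ is obtained there as a limit of combinations of BPHZ constants. These are integrals of the mollifier and of a truncated heat kernel whose support can be taken arbitrarily small, so they do not feel the periodicity. Thus $C^\rho$ is the same on all our tori. The Yang--Mills flow on $\T_L$ is global \cite{Ra}. Hence an orbit $a\in\St/\!\sim$ determines a gauge class $\Phi_sa$ of smooth connections for every $s>0$.

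\subsection{Rescaling and admissible initial data}

Let $N$ be large and $\e=N^{-1/2}$. A field in \emph{$N$--units} is $A^{(N)}(t,x)=N^{-1}A(t/N^2,x/N)$. In these units the noise has strength $\e$. Whenever we work at scale $N$ we assume that $L\leq N^m$ for some fixed $m$, on which constants may depend. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(N^{-\infty})$, that is $O(N^{-p})$ for every $p$, uniformly in the data. A bound $N^{o(1)}$ means a bound $N^\iota$ for every fixed $\iota>0$. Put
$$
\rn{b}=\|b\|_{C^\eta}+\sup_{t<1}\big(t^\delta\|\mathcal Q_tb\|_{C^\beta}\big)^{1/2}.
$$

\begin{lemma}\label{rough}
The following statements hold uniformly in $L\geq1$.

(i) $\rn{b+v}\lesssim\rn{b}+\|v\|_{C^{-\kappa}}$.

(ii) $\rn{hb}\lesssim\|h\|_{C^2}\rn{b}$ for a smooth matrix function $h$. If $h$ is supported in a ball of radius less than a quarter of the sides of two tori, the bound also holds for $hb$ moved to the second torus.

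(iii) $\rn{b^{(\lambda)}}\lesssim\lambda^{-1/2+\kappa/4}\rn{b}$ for $\lambda\geq\frac12$.

(iv) For given $t\leq1$, w.o.p.\ $\rn{\Psi(t)}+\sup_{t'\leq1}\|\Psi(t')\|_{C^\eta}\leq N^{o(1)}$.

Moreover, the operations in (ii) and the addition of elements of $C^{-\iota}$, for small $\iota>0$, preserve $\St$ and its bounded sets.
\end{lemma}

\begin{proof}
In (i) the new terms of $\mathcal Q_t$ are $O(t^{-3/4-\kappa})$ in $L_\infty$, and $\delta>\frac45$. For (ii) use $P_t(hb)=hP_tb+O(t^{(1+\eta)/2})$ and $\partial P_t(hb)=h\partial P_tb+O(t^{\eta/2})$. They give $\mathcal Q_t(hb)=(h\otimes h)\mathcal Q_tb+O(t^\eta)$. Distant periodic images add only a smooth term to $P_t(hb)$. In (iii) the two parts of the norm are multiplied by at most $C\lambda^{-1-\eta}$ and $C\lambda^{-(1+\hat\beta)/2}$. Part (iv) follows from the moment bounds of \cite[Section 3]{CCHS}, which are local, and a union bound over unit cubes. The same computations apply to differences. For the last term of the metric use $|\int_IP_tv|\leq|I|^\alpha t^{\theta(1-\alpha)}\|P_tv\|_{L_\infty}$, and integration by parts along $I$ for $hP_tb$.
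\end{proof}

Let $M$ be a constant, to be fixed in Section \ref{runs}. We call $a\in\St$ \emph{$N$--admissible} if
$$
a^{(N)}=Z+b,\qquad Z\text{ is smooth},\quad\|Z\|_{C^{10}}\leq M,\quad\rn{b}\leq\e N^{2\kappa},
$$
and \emph{$N$--small} if this holds with $Z=0$. By Lemma \ref{rough} every $a\in\St$ is $N$--small for all large $N$. By the same lemma, if $a$ is $N$--admissible, then $a$ and its product with any cutoff function of bounded $C^2$ norm are $N^3$--small.

\subsection{One step of the dynamic}

A \emph{step} is a time interval whose length in $N$--units is $\tau\in[\frac12N^{-8\kappa},N^{-8\kappa}]$. For admissible $a$ let $Z(t)=\F_tZ$. Let $u=u^b+u^\xi$ solve the linearization of the DeTurck flow along $Z(t)$, where $u^b$ has initial value $b$ and no forcing, and $u^\xi$ has initial value $0$ and forcing $\e\xi$. Standard parabolic estimates give
\begin{equation}\label{det}
\sup_{t\leq\tau}\|Z(t)\|_{C^{10}}\lesssim1,\qquad\|Z(\tau)\|_{C^{11}}\lesssim N^{4\kappa},\qquad\|u^b(\tau)\|_{C^{11}}\leq\e N^{50\kappa}.
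\end{equation}

\begin{proposition}\label{step}
Let $a$ be $N$--admissible. Then w.o.p.\ $A_a$ exists during the step, and in $N$--units $A_a(\tau)=Z(\tau)+u(\tau)+r$ with
$$
\sup_{t\leq\tau}\|u(t)\|_{C^{-3/4}}\leq\e N^{3\kappa},\qquad\|r\|_{C^{-\kappa}}\leq\e^{3/2},\qquad\rn{u^\xi(\tau)+r}\leq\e N^\kappa .
$$
Also $\|u^\xi(\tau)-\Psi^{(N)}(\tau)\|_{L_\infty}\leq1$. The same holds deterministically for $\F_\tau a$, with $u^\xi=0$ and $\|r\|_{L_\infty}\leq\e^{3/2}$.
\end{proposition}

\begin{proof}
By the Schauder estimate, $\|u^\xi-\Psi^{(N)}\|_{L_\infty}\lesssim\sup_t\|\Psi^{(N)}(t)\|_{C^\eta}$. In view of Lemma \ref{rough} it remains to prove existence and the bound on $r$. We follow the construction of \cite[Section 5]{CCHS} and track the powers of $N$. Return to the original units, keeping the letters $Z,b$, and put $T=\tau N^{-2}$.

We use the BPHZ model for (\ref{Lang}) with noise symbol $\Xi$ of degree $-\frac52-\kappa$, and the spaces $\D^{\gamma,\nu}$ of \cite[Section 6]{H} over $(0,T]$, with $\gamma=\frac74$ and with values in sectors of regularity at least $\nu$. All norms are suprema over unit cubes. The model converges as $\rho\to0$ with all moments on each cube \cite{CH}, so w.o.p.\ its norm is $N^{o(1)}$. We need three facts.
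\begin{itemize}
\item The exponents $\nu$ add under multiplication \cite[Proposition 6.12]{H}.
\item For $-2<\nu\leq-2\kappa$ and $\gamma'>0$, the abstract heat convolution $\G$ from time $0$ maps $\D^{\gamma',\nu}$ to $\D^{\gamma,-2\kappa}$ with norm $N^{o(1)}T^{1+\kappa+\nu/2}$ \cite[Theorem 7.1, Lemma 7.3]{H}.
\item Let $\nu<-2$, and let $\omega\in C^\nu$ be supported in $t\geq0$ and agree for $t>0$ with the reconstruction of $f\in\D^{\gamma',\nu}$. Then the convolution $\G^\omega f\in\D^{\gamma,\nu+2}$, defined with $\omega$ in place of the reconstruction, is bounded in terms of $f$ and $\omega$ \cite[Section 4]{GH}.
\end{itemize}

Let $B(t)=\chi(N^2t)P_tb$, where $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Then
\begin{equation}\label{B}
|\partial^jB(t)|\lesssim N^\kappa t^{-1/4-\kappa/2-j/2}.
\end{equation}
So $\bY=B+\G^{1_{t>0}\xi}\Xi$ has norm $N^{\kappa+o(1)}$ in $\D^{\gamma,-1/2-\kappa}$. Test $\omega=1_{t>0}Q(B+\Psi,B+\Psi)$ at a parabolic scale $\lambda\leq1$. The term $Q(B,B)$ gives $O(N^{4\kappa}\lambda^{-2-\kappa})$, by integrating in $t$ the bound on $\mathcal Q_tb$. The mixed terms are Gaussian, and the covariance of $\Psi(t)$ is at most a multiple of $(1-\Delta)^{-1}$. By (\ref{B}), the embedding $L_{6/5}\subset H^{-1}$ and Minkowski's inequality in $t$, their standard deviation is $O(N^\kappa\lambda^{-2-\kappa})$. The term $Q(\Psi,\Psi)$ is centred and lies in the second chaos. Its covariance has a singularity of order $4$ in parabolic dimension $5$, so its standard deviation is $O(\lambda^{-2})$. These bounds are uniform in $\rho$. By Kolmogorov's criterion $\omega$ converges in $C^{-2-2\kappa}$ as $\rho\to0$, and w.o.p.\ $\bV=\G^\omega Q(\bY,\bY)$ has norm $N^{4\kappa+o(1)}$ in $\D^{\gamma,-2\kappa}$.

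For a complex parameter $z$ put $\bA=z\bY+\bU$ and consider in $\D^{\gamma,-2\kappa}$ the equation
\begin{equation}\label{fix}
\bU=P_tZ+z^2\bV+\G\big(Q(\bA,\bA)-z^2Q(\bY,\bY)+[\bA_j,[\bA_j,\bA]]+z^2\check C\bA\big).
\end{equation}
After expanding, every term under $\G$ has $\nu>-2$. Put $\sigma=T^{1/4-\kappa/2}\leq\e$, $y=|z|\sigma\|\bY\|$ and $w=\sigma^2\|\bU\|$. By the first two facts, $\sigma^2$ times the norm of the right hand side is at most
\begin{equation}\label{contr}
C\sigma^2N+|z|^2\sigma^2\|\bV\|+N^{o(1)}\big(yw+w^2+(y+w)^3+|z|^2\sigma^4(y+w)\big),
\end{equation}
and the corresponding bound holds for differences. Here $\sigma^2N\asymp N^{-2\kappa+8\kappa^2}$. For $|z|\leq z_0:=\e^{-1}N^{-4\kappa}$, both $y$ and $|z|^2\sigma^2\|\bV\|$ are at most $N^{-2\kappa}$. Hence (\ref{fix}) is a contraction on the ball $w\leq N^{-\kappa}$. Its solution is holomorphic in $z$ and has norm $O(N^{1+\kappa})$. By Cauchy's estimate,
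\begin{equation}\label{cauchy}
\big\|\bU|_{z=1}-\bU|_{z=0}-\partial_z\bU|_{z=0}\big\|\lesssim N^{1+\kappa}z_0^{-2}=N^{9\kappa}.
\end{equation}

The equations for $\bA|_{z=0}$ and $\partial_z\bA|_{z=0}$ contain no singular products, and their reconstructions are $Z(t)$ and $u(t)$. For $z=1$ and $\rho>0$ the reconstruction of $\bA$ is the solution of (\ref{Lang}) started at $a$, by \cite{BCCH} and \cite[Proposition 5.7]{CCHS}. So for $\rho=0$ it equals $A_a$ as long as the latter exists.

The only component of $\bU$ of negative degree is the constant $z^2\mathcal IQ(\mathcal I\Xi,\mathcal I\Xi)$. Its realization is $z^2V$, where $V$ is a logarithmically correlated field in the second chaos. For every $\iota>0$, $V$ is continuous in time with values in $C^{-\iota}$, with norm $N^{o(1)}$ w.o.p. The rest of $\bU$ reconstructs to the coefficient of $\mathbf 1$, which is at most $t^{-\kappa}\|\bU\|$. Thus $A_a-\Psi-V$ is bounded away from $t=0$, and by Lemma \ref{rough} $A_a$ cannot explode before time $T$. Finally (\ref{cauchy}) gives $r=V(T)+O(N^{12\kappa})$, which is $O(\e^2N^{13\kappa})$ in $C^{-\kappa}$ in $N$--units. Without noise and counter term the proof is the same, with $V=0$.
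\end{proof}

\subsection{Locality of one step}

Denote by $\NN(\bA)$ the sum of the quadratic, cubic and $\check C$ terms, and write $\NN(\bA)-\NN(\bA')=\NN'(\bA,\bA')(\bA-\bA')$. By (\ref{contr}), for $z=1$ and for arguments in the ball of the contraction,
\begin{equation}\label{half}
\G\NN'(\bA,\bA')\text{ has norm }o(1)\text{ on }\D^{\gamma,-2\kappa}.
\end{equation}

\begin{lemma}\label{local}
Let $a,a'$ be $N$--admissible on two tori. Suppose that in the original units the two noises coincide on a ball $B_R$, and that $|a-a'|\leq d\leq1$ there. Let $n\geq N$. Then w.o.p., at the end of a step,
$$
|A_a-A_{a'}|\leq N(d+e^{-n})\quad\text{on }B_{R-4n^2}.
$$
The same holds deterministically for the DeTurck flow.
\end{lemma}

\begin{proof}
The two models coincide over $B_{R-n}$. There $\bD=\bA-\bA'$ belongs to $\D^{\gamma,-2\kappa}$ and has norm at most $N^2$, since $b-b'=O(N)$ on $B_R$. Moreover $\omega-\omega'$ is there the ordinary reconstruction of $Q(\bY,\bY)-Q(\bY',\bY')$: for $\rho>0$ both are the same integrable function. Hence the source in the equation for $\bD$ is $\NN'(\bA,\bA')\bD$ over $B_{R-n}$.

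For $R'\leq R-n$ split the sources and the initial data by a spatial cutoff at the boundary of $B_{R'}$. The outer parts have norms polynomial in $N$. They reach $B_{R'-n}$ only through the Gaussian tail of the heat kernel, and contribute $O(e^{-n})$. By (\ref{half}) the norms over balls satisfy
$$
\|\bD\|_{B_{R'-n}}\leq C(d+e^{-n})+\tfrac12\|\bD\|_{B_{R'}} .
$$
Iterate this $\lceil2n\rceil$ times. As $\bD$ has no component of negative degree, its reconstruction at time $T$ is at most $T^{-\kappa}$ times its norm.
\end{proof}

\section{Analytic tools}\label{tools}

The results of this section are deterministic. It is here that the assumptions on $\mathtt K$ are used.

\subsection{Bounded gauges and derivative estimates}

\begin{lemma}\label{gauge}
Let $Z$ be a smooth connection on $\T_L$, $L\geq10$, with $\cv{Z}\leq1$.

(i) There is a smooth $g$ with $\|g\cdot Z\|_{C^{10}}<M_1$, where $M_1$ depends only on $\mathtt K$.

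(ii) If $\|g_0\cdot Z\|_{C^{10}(B_R)}\leq M_1+1$ on an embedded ball, then there is a smooth $g$ on $\T_L$ with $g=g_0$ on $B_{R-10}$ and $\|g\cdot Z\|_{C^{10}}<M_2$, where $M_2\geq M_1$ depends only on $\mathtt K$.
\end{lemma}

\begin{proof}
Divide the torus into cubes of side between $1$ and $2$. Near each cell $c$ of this complex a radial gauge $h_c$ makes $h_c\cdot Z$ bounded in $C^{10}$. So near $c$ a bound on $g\cdot Z$ in $C^{10}$ is equivalent to a bound on $gh_c^{-1}$ in $C^{11}$.

We construct $g$ on the cubical neighbourhood of width $4^{-1-i}$ of the $i$--skeleton, for $i=0,1,2,3$. At vertices take $g=h_c$. For a cell of dimension $i\geq1$, the map $gh_c^{-1}$ is given near $\partial c$ and lies in a fixed bounded subset of $C^{11}$. By the Arzel\`a--Ascoli theorem it equals $f\exp\upsilon$, where $f$ belongs to a fixed finite set of smooth maps and $\upsilon$ is bounded in $C^{11}$. Since $\pi_0(\mathtt K)=\pi_1(\mathtt K)=\pi_2(\mathtt K)=0$, each $f$ extends from a thinner neighbourhood of $\partial c$ to a neighbourhood of $c$. We extend $\upsilon$ by a cutoff. The neighbourhoods of different $i$--cells overlap only where $g$ was already defined. This proves (i). For (ii) take $g=g_0$ near all cells contained in $B_{R-2}$.
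\end{proof}

Since the inequalities are strict, $g$ can be taken from a countable set, hence measurably in the data.

Along the Yang--Mills flow one has the Bochner inequalities
\begin{equation}\label{boch}
(\partial_t-\Delta)|\nabla^jF|^2\leq-2|\nabla^{j+1}F|^2+C_j\sum_{i\leq j}|\nabla^iF||\nabla^{j-i}F||\nabla^jF| .
\end{equation}
We use two consequences of the maximum principle.
\begin{itemize}
\item[(B1)] There is $c_0\in(0,1)$ such that, as long as $\cv{A(t)}\leq c_0$,
$$
\cv{A(t)}^2\leq e^{-t}\cv{A(0)}^2+2\int_0^te^{s-t}\|F(s)\|_{L_\infty}^2ds .
$$
\item[(B2)] If $|F|\leq4$ on a cylinder, then $|\nabla^jF|\leq C$ for $j\leq10$ at unit distance from its parabolic boundary.
\end{itemize}
For (B1) sum (\ref{boch}) over $j\leq10$. For (B2) note inductively that $(\partial_t-\Delta)(\chi^2|\nabla^jF|^2+C|\nabla^{j-1}F|^2)\leq C'$ for a cutoff $\chi$. If the flow has small jumps, both arguments remain valid, with the accumulated jumps of the $|\nabla^jF|^2$ added to the bounds.

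\subsection{A covering lemma}

Let $Q_\varrho(z)$ be the closed ball in $\R\times\R^3$ for the metric $d=\max(|t-t'|^{1/2},|x-x'|)$, and let $Q_\varrho=Q_\varrho(0)$. A point $z$ is a \emph{$\Lambda$--peak of radius $r$} of a function $f\geq0$ if $f(z)=r^{-2}$ and $f\leq4r^{-2}$ on $Q_{\Lambda r}(z)$, this cylinder being contained in the domain of $f$.

\begin{lemma}\label{cover}
Let $\Lambda,K,R\geq1$, let $f:Q_{256R}\to[0,1]$ be measurable, and let $\nu$ be a measure on $Q_{256R}$. Suppose that

(i) $\nu(Q_\varrho)\leq K\big(\varrho^{-2}\int_{Q_{2\varrho}}f^2+\varrho^{-1}\big)$ for $R\leq\varrho\leq128R$;

(ii) $\nu(Q_{\Lambda r}(z))\geq(Kr)^{-1}$ for every $\Lambda$--peak $z$ of radius $r$.

Then $\int_{Q_R}f^2\lesssim K^4\Lambda^{12}R^{9/5}$.
\end{lemma}

\begin{proof}
Fix $R\leq\varrho\leq64R$. All peaks have radius at least $1$. Starting with the smallest radii, choose disjoint peak cylinders $Q_{\Lambda r_i}(z_i)\subset Q_{2\varrho}$ so that the cylinder in $Q_{2\varrho}$ of any peak of radius $r'$ meets one with $r_i\leq2r'$.

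Let $z\in Q_\varrho$ and $f(z)=r^{-2}$ with $r\leq\varrho/(4\Lambda)$. If $z$ is not a peak, move to a point of $Q_{\Lambda r}(z)$ where $f>4r^{-2}$, and repeat. As $f\leq1$, we arrive at a peak of radius at most $r$ within distance $2\Lambda r$ of $z$. So $r_i\leq2r$ and $d(z,z_i)\leq5\Lambda r$ for some $i$. Therefore on $Q_\varrho$
$$
f(z)^3\lesssim\sum_i\big(r_i+d(z,z_i)/\Lambda\big)^{-6}+(\Lambda/\varrho)^6 .
$$
We integrate in parabolic dimension $5$ and use (ii):
$$
\int_{Q_\varrho}f^3\lesssim\Lambda^5\sum_ir_i^{-1}+\Lambda^6\varrho^{-1}\leq K\Lambda^5\nu(Q_{2\varrho})+\Lambda^6\varrho^{-1}.
$$
By (i) and H\"older's inequality, $h(\varrho)=1+\varrho\int_{Q_\varrho}f^3$ satisfies $h(\varrho)\lesssim K^2\Lambda^6h(4\varrho)^{2/3}$. Four iterations, starting from $h(256R)\lesssim R^6$, give $h(R)\lesssim K^6\Lambda^{18}R^{32/27}$. Finally $\int_{Q_R}f^2\lesssim R\,h(R)^{2/3}$, and $\frac{64}{81}<\frac45$.
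\end{proof}

\subsection{Instability of Yang--Mills connections on $\R^3$}

The next theorem requires no decay at infinity and no finiteness of the action.

\begin{theorem}\label{liou}
Let $A$ be a $C^9$ connection on $\R^3$ with bounded curvature. If $J(A)=0$ and $H_A\geq0$ on compactly supported forms, then $F_A=0$.
\end{theorem}

\begin{proof}
Suppose first that $\nabla F=0$. Then $[F_{ij},F_{kl}]=[\nabla_i,\nabla_j]F_{kl}=0$, so in a radial gauge $F$ is constant and $A$ takes values in a Cartan subalgebra. If $F\neq0$, some root does not vanish on $F$, as $\kk$ is semisimple. After a rotation, $F_{12}$ acts on the root space as $\mathrm ib$ with $b>0$, and $F_{13},F_{23}$ act as zero. On forms $(\varphi,-\mathrm i\varphi,0)$ with values in this space $H_A=\nabla^*\nabla-2b$. The spectrum of the magnetic Laplacian $\nabla^*\nabla$ begins at $b$. This contradicts $H_A\geq0$.

In general we may assume by scaling that $|F|\leq1$. We apply Lemma \ref{cover} to the time independent function $f=|F|$ and to $\nu=|\nabla F|^2dx\,dt$. The $1$--form $*F$ is annihilated by $d_A$ and $d_A^*$. So by (\ref{H}), for a cutoff $\chi$,
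$$
0\leq\langle\chi{*F},H_A(\chi{*F})\rangle=2\int|d\chi|^2|F|^2-\int|\nabla(\chi F)|^2 .
$$
This gives condition (i).

Condition (ii) holds for some $\Lambda$ and $K$. Otherwise rescaling at peaks gives connections $A_n$ with $J=0$, $H\geq0$, $|F(0)|=1$, $|F|\leq4$ on $B_n$, and $\int_{B_n}|\nabla F|^2\to0$. By (B2) for $j\leq3$, a subsequence converges in radial gauge in $C^2_{loc}$. The limit has $\nabla F=0$, $F\neq0$ and $H\geq0$, which we have excluded.

The lemma now gives $\int_{B_R}|F|^2\lesssim R^{-1/5}$ for all $R\geq1$.
\end{proof}

Call $A$ \emph{$C_1$--unstable at $0$} if there is a smooth form $v$ supported in $B_{C_1}$ with $\|v\|_{L_2}=1$, $|\nabla^jv|\leq C_1$ for $j\leq4$, and $\langle v,H_Av\rangle\leq-1/C_1$.

\begin{corollary}\label{unst}
For every $C$ there is $C_1$ with the following property. If $|\nabla^jF|\leq C$ for $j\leq10$ and $|J|\leq1/C_1$ on $B_{C_1}$, and if $|F(0)|\geq\frac12$, then $A$ is $C_1$--unstable at $0$.
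\end{corollary}

\begin{proof}
Counterexamples with $C_1\to\infty$ have a subsequence which converges in radial gauge in $C^9_{loc}$. By Theorem \ref{liou} the limit has a smooth compactly supported negative direction. This direction serves for all late terms of the subsequence.
\end{proof}

\section{Stochastic estimates uniform in the volume}\label{est}

In this section we state and prove the main estimate. Sections \ref{runs}--\ref{base} treat tori of polynomial size, and Section \ref{ind} removes this restriction.

\subsection{The main statement}

\begin{theorem}\label{main}
The process $\fa_t$ does not explode. For all $j\geq0$, $p\geq1$ and $s_0,t_0>0$ there is $C$ such that
\begin{equation}\label{mom}
\E|\nabla^jF(\Phi_s\fa_t)(x)|^p\leq Cs^{-p(3+2j)/4}
\end{equation}
for all $L\geq1$, all initial conditions in $\St$, all $t\geq t_0$, $0<s\leq s_0$ and $x\in\T_L$. Moreover,
\begin{equation}\label{free}
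\lim_{s\to0}\,(8\pi s)^{3/2}\,\E|F(\Phi_s\fa_t)(x)|^2=\dim\kk ,
\end{equation}
uniformly in $L$, $x$, $t\geq t_0$ and the initial condition.
\end{theorem}

\subsection{A Yang--Mills flow with small jumps}\label{runs}

We fix $M=M_2$, work in $N$--units, and put $\ell=\log N$. A \emph{run} is a sequence of steps, with deterministic end points and total length at most $N^3$, which starts from an admissible $Z+b$. After each step we write the field as $Z^++b^+$, where
$$
Z^+=Z(\tau)+u^b(\tau),\qquad b^+=u^\xi(\tau)+r .
$$
We then choose, in any adapted way, a smooth $g$ with $\|g\cdot Z^+\|_{C^{10}}\leq M$, and start the next step from $g\cdot Z^++\Ad_gb^+$. The run stops at the first time $\zeta$ at which a conclusion of Proposition \ref{step} fails or the smooth part has $\cv{\cdot}>1$. Before $\zeta$ such a $g$ exists by Lemma \ref{gauge}. It is bounded in $C^{11}$, so the new data are admissible by Lemma \ref{rough}.

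W.o.p.\ a run can stop only because of the curvature. By Theorem \ref{known}(iii), the joint law of the orbits at the ends of the steps before $\zeta$ is dominated by that of the Markov process.

Define a time dependent gauge transformation $k$ by $k^{-1}\partial_tk=-d^*Z(t)$ within steps, and by replacing $k$ with $kg^{-1}$ between them. Put $X=k\cdot Z$ and $U=\Ad_ku$, taken right continuous. Since $k$ is adapted, $dW=\Ad_k\xi\,dt$ defines a cylindrical Wiener process. Within a step,
$$
\partial_tX=-J(X),\qquad\partial_tU=-\Hess_XU-d_X(\Ad_kd^*u)+\e\Ad_k\xi .
$$
At the end of a step $X$ jumps by $\Ad_ku^b(\tau)$, and $X+U$ jumps by $\Ad_kr$.

We shall rescale once more, taking as the unit of length some $\varrho\in[\frac12,e^{\sqrt\ell}]$. This changes all bounds by factors $N^{o(1)}$. Let $\|\varphi\|_j=\sum_{i\leq j}\|\nabla^i\varphi\|_{L_1}$, with the connection $X$. By (\ref{det}) and Proposition \ref{step}, in any of these units the following holds before $\zeta$, on time intervals of length $N^{o(1)}$.
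\begin{itemize}
\item[(K1)] $X$ follows the Yang--Mills flow, with jumps whose covariant $C^{11}$ norms add up to at most $\e^{0.9}$.
\item[(K2)] $|\langle U,\varphi\rangle|\leq\e^{0.9}\|\varphi\|_1$. The jumps of $X+U$ add up to at most $\e^{1.4}$ in the norm dual to $\|\cdot\|_1$. Between jumps,
$$
d\langle U,\varphi\rangle=\big(-\langle U,\Hess_X\varphi\rangle+O(\e^{0.9}\|d_X^*\varphi\|_2)\big)dt+\e\varrho^{1/2}\langle\varphi,dW\rangle .
$$
\end{itemize}

\subsection{Escape from unstable connections}

Fix a constant $C_1$. We say that a run \emph{lingers} at $(t_*,x_*,\varrho)$ if, after moving $(t_*,x_*)$ to the origin and taking $\varrho$ as the unit of length, the run is not stopped on $[0,\ell^4]$, $X(0)$ is $C_1$--unstable at $0$, and
\begin{equation}\label{ling}
|\nabla^jF|\leq C_1\ (j\leq10),\qquad|\nabla^jJ|\leq\ell^{-20}\ (j\leq4)\qquad\text{on }[0,\ell^4]\times B_{\ell^{20}} .
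\end{equation}

\begin{proposition}\label{escape}
For large $N$, the conditional probability of lingering at $(t_*,x_*,\varrho)$, given the past up to $t_*$, is at most $\e^{1/5}$.
\end{proposition}

\begin{proof}
Condition on the past. Fix one deterministic path $X'$ with $X'(0)=X(0)$ which satisfies (K1) and (\ref{ling}). If there is none, there is nothing to prove. We work on the event of lingering and put $D=X-X'$. By (\ref{ling}) and (K1), both paths stay within $O(\ell^{-16})$ of $X(0)$ in $C^4(B_{\ell^{20}})$. Sobolev norms below are taken with the connection $X(0)$.

\emph{Step 1: $D$ is almost as small as the noise.} Since $d_X^*J(X)=0$, the difference $\Gamma=J(X)-J(X')$ satisfies between jumps
$$
\partial_tD=-\Gamma,\qquad\partial_t\Gamma=-H_X\Gamma-(H_X-H_{X'})J(X').
$$
Let $w=\chi\exp(-\ell^{-12}\sqrt{1+|x|^2})$, where $\chi$ cuts off in the outer unit shell of $B_{\ell^{20}}$. Let $H_0$ be $H_{X(0)}$ on this ball with Dirichlet conditions. Then $f=w\Gamma$ satisfies $f(0)=0$ and
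$$
\|(\partial_t+H_0)f\|_{H^{-1}}\lesssim\ell^{-12}\big(\|f\|_{L_2}+\|wD\|_{L_2}\big)+\e^2 .
$$
The jumps of $f$ and $wD$ add up to at most $\e^{0.85}$ in $L_2$. Let $S(t)$ be the maximum of $\e^{0.8}$ and $\sup_{s\leq t}\|f(s)\|_{L_2}$. Then $\|wD(t)\|_{L_2}\lesssim\ell^4S(t)$. By Duhamel's formula, $S(t+2)\lesssim S(t)$ and
$$
\|f(t+h)-e^{-hH_0}f(t)\|_{L_2}\lesssim\ell^{-8}S(t),\qquad0\leq h\leq2 .
$$
As $H_0$ is self--adjoint, $\|e^{-H_0}f\|^2\leq\|f\|\,\|e^{-2H_0}f\|$. Applying this to $f(s)$ for all $s\leq t$ we get
$$
S(t+1)^2\leq(1+C\ell^{-8})S(t)S(t+2),\qquad t\geq1 .
$$
So the numbers $q_i=\log(S(i+1)/S(i))\geq0$ satisfy $q_{i+1}\geq q_i-C\ell^{-8}$. By (\ref{ling}) their sum over $1\leq i\leq\ell^4-1$ is $O(\ell)$. Hence $q_i\lesssim\ell^{-3}$ for $i\leq\ell^4/2$, and $S(\ell^2)\lesssim\e^{0.8}$. Interpolation with the $C^4$ bound gives, for $t\leq\ell^2$,
\begin{equation}\label{Dsmall}
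\|D(t)\|_{H^j(B_{\ell^4})}\leq\ell^C\e^{0.8-0.2j},\qquad j=0,1,2 .
\end{equation}

\emph{Step 2: a deterministic test form.} Let $v$ be the unstable direction of $X(0)$. Solve $\partial_t\varphi=H_{X'(t)}\varphi$ backwards from $\varphi(\ell^2)=v$ on $B_{\ell^4}$, with Dirichlet conditions. Put $q=\langle\varphi,H_{X'}\varphi\rangle/\|\varphi\|_{L_2}^2$. By the Cauchy--Schwarz inequality, $q$ can increase backwards in time only through the variation of $H_{X'}$. This happens at rate $O(\ell^{-20})(C+q)$, apart from negligible jumps. So $-C\leq q\leq-1/(2C_1)$ on $[0,\ell^2]$. Now $\partial_t\log\|\varphi\|_{L_2}=q$. After normalizing $\|\varphi(0)\|_{L_2}=1$ we thus have
$$
\|\varphi(t)\|_{L_2}\leq1,\qquad\|\varphi(t)\|_{L_2}\gtrsim1\text{ for }t\leq1,\qquad\|\varphi(\ell^2)\|_{H^4}\lesssim e^{-c\ell^2}.
$$
Kato's inequality gives $|\varphi(t,x)|\lesssim e^{C\ell^2-|x|}$. We may therefore cut $\varphi$ off near $|x|=\ell^4/2$, at the cost of errors $O(e^{-\ell^3})$ which we omit. By parabolic regularity $\|\varphi(t)\|_{H^2}\lesssim1$.

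Differentiating $d_A^*J(A)=0$ in the direction $\varphi$ gives $d_A^*\Hess_A\varphi=[\varphi_j,J_j]$. It follows that $\psi=d_{X'}^*\varphi$ solves the backward heat equation $\partial_t\psi=\nabla^*\nabla\psi$ between jumps. Its terminal value is negligible, and its jumps are controlled by (K1). Hence $\|\psi(t)\|_{H^2}\leq\e^{0.8}$.

\emph{Step 3: a Gaussian variable is confined.} We compute the increment of $\langle D+U,\varphi\rangle$ over $[0,\ell^2]$ from (K2) and $\partial_t\varphi=\Hess_{X'}\varphi+d_{X'}\psi$. The linear terms cancel. The remaining drift consists of
\begin{gather*}
\langle J(X')+\Hess_{X'}D-J(X),\varphi\rangle,\qquad\langle U,(\Hess_{X'}-\Hess_X)\varphi\rangle,\\
\langle D+U,d_{X'}\psi\rangle,\qquad O(\e^{0.9}\|d_X^*\varphi\|_2).
\end{gather*}
By (\ref{Dsmall}) and Step 2 these are at most $\ell^C$ times $\e^{1.4}$, $\e^{1.3}$, $\e^{1.6}$ and $\e^{1.3}$, respectively. The jumps of $X+U$ contribute $\ell^C\e^{1.4}$, and the terminal value is negligible. The initial value and the jumps of $X'$ are deterministic. So there is a deterministic number $c_*$ such that lingering implies
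$$
\Big|\e\varrho^{1/2}\int_0^{\ell^2}\langle\varphi,dW\rangle-c_*\Big|\leq\e^{5/4}.
$$
The stochastic integral is Gaussian with variance bounded below. This event has probability $O(\e^{1/4})$.
\end{proof}

\begin{corollary}\label{diss}
W.o.p., every $\ell^{21}$--peak $z$ of $|F_X|$ on $[0,\zeta)\times\R^3$ of radius $\varrho\leq\frac12e^{\sqrt\ell}$ satisfies
$$
\int_{Q_{\ell^{21}\varrho}(z)}|J(X)|^2\geq\ell^{-300}\varrho^{-1}.
$$
\end{corollary}

\begin{proof}
Suppose that a peak violates the inequality, and take its radius $\varrho\geq1$ as the unit of length. By (B2), $|\nabla^jF|\leq C$ for $j\leq10$ inside its cylinder. So $|J|$ is Lipschitz in space and time, up to negligible jumps, and hence $|J|\lesssim\ell^{-50}$. Interpolation with the bound on $\nabla^9J$ gives $|\nabla^jJ|\leq\ell^{-21}$ for $j\leq4$. In particular $|F|\geq\frac12$ at the spatial centre during a time $\ell^6$, and Corollary \ref{unst} applies at each of these times.

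Thus, with a suitable absolute $C_1$, the run lingers on $\lceil\ell\rceil$ consecutive time windows. After doubling $C_1$ we may take the parameters $(t_*,x_*,\varrho)$ of the first window from a grid of mesh $1/N$. For given parameters this has probability at most $\e^{\ell/5}=O(N^{-\infty})$ by Proposition \ref{escape}. The grid has polynomially many points.
\end{proof}

\subsection{The base case}\label{base}

Put $R=\ell^{10^4}$ and $\vartheta=2(256R)^2$. An admissible field is \emph{$N$--good} if $\cv{Z}\leq\vartheta^{-2}$. In particular $N$--small fields are $N$--good.

\begin{proposition}\label{decay}
W.o.p.\ a run from an $N$--good field does not stop. If its length is at least $\vartheta^4$, then w.o.p.\ its final orbit contains an $N$--good field and an $N/2$--good field.
\end{proposition}

\begin{proof}
We work on the event of Corollary \ref{diss}, assuming that no step fails, and at times before $\zeta$. We claim that for $\frac12\leq\varrho\leq\vartheta^2$,
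\begin{equation}\label{quarter}
\sup_{[t-\vartheta\varrho^2,\,t]}\|F\|_{L_\infty}\leq\varrho^{-2}\quad\Longrightarrow\quad\|F(t)\|_{L_\infty}\leq\tfrac14\varrho^{-2}.
\end{equation}
Take $\varrho$ as the unit of length. Between jumps, for any Lipschitz weight $\chi(x)$,
\begin{equation}\label{energy}
\frac d{dt}\int\chi^2|F|^2\leq-\int\chi^2|J|^2+C\int|d\chi|^2|F|^2 .
\end{equation}
Apply Lemma \ref{cover} to $f=|F|$ and $\nu=|J|^2dx\,dt$, on cylinders centred at time $t-\vartheta/2$, with $\Lambda=\ell^{21}$ and $K=\ell^{300}$. Condition (i) follows from (\ref{energy}) and (K1), and (ii) is Corollary \ref{diss}. Sum the resulting bounds over a cover of $\R^3$ by balls of radius $R$. We find that for each $x$ the weighted energy $\int e^{-|y-x|/R}|F(y)|^2dy$ is $O(\ell^{1452}R^{-1/5})=o(1)$ at some time in $[t-\vartheta,t]$. By (\ref{energy}) it is still $o(1)$ at time $t$. Since $|\nabla F|\leq C$ by (B2), we get $|F(t,x)|=o(1)$. This proves (\ref{quarter}).

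Next, $\|F(t)\|_{L_\infty}<4\vartheta/t$ for $t\leq2\vartheta^4$. Indeed, let $t$ be the first time when this fails. Then $t\geq4\vartheta$, as $|F|\leq1$. The jumps being small, the premise of (\ref{quarter}) holds with $\varrho^2=t/(10\vartheta)$, and its conclusion is a contradiction.

By (\ref{boch}) with $j=0$ we also have $|F|\leq2\vartheta^{-2}$ for $t\leq c\vartheta^2$. So $|F|\lesssim\vartheta^{-1}$ up to time $2\vartheta^4$. By (B1), $\cv{X}=o(1)$ on this interval, so the run does not stop, and $\cv{X(t)}\lesssim\vartheta^{-3}$ for $\vartheta^4\leq t\leq2\vartheta^4$. Repeating the argument from the times $\vartheta^4,2\vartheta^4,\dots$ extends this bound to all $t\geq\vartheta^4$. The last assertion follows from Lemmas \ref{gauge} and \ref{rough}, applied in $N$--units or in $N/2$--units.
\end{proof}

\begin{corollary}\label{down}
The process $\fa_t$ does not explode. If $L\leq N^m$ and $t\geq2/N$, then for every $a\in\St$ and every measurable $f:\St/\!\sim\,\to[0,1]$,
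$$
\PP_tf(a)\leq\sup\{f(a'):a'\text{ is $N$--admissible}\}+O(N^{-\infty}),
$$
uniformly in $a$, $f$, $t$ and $L$.
\end{corollary}

\begin{proof}
The field $a$ is $2^nN$--good for some $n$. For $i=n,\dots,1$ make a run at scale $2^iN$ of duration $(2^iN)^{-1}$ in the original units. Then make a run at scale $N$ up to time $2/N$. By Proposition \ref{decay} the result is $N$--good, except with probability $\sum_iO((2^iN)^{-\infty})$, a bound independent of $n$. Further runs at scale $N$ show that the process survives up to any given time w.o.p. Letting $N\to\infty$ gives non--explosion. The inequality for $t>2/N$ now follows from the Markov property.
\end{proof}

\subsection{The induction step}\label{ind}

From now on we use the original units.

\begin{proposition}\label{compare}
Fix $j$ and $s_0$, and let $2N^{-2}\leq s\leq s_0$ with $N$ large.

(i) If $a$ is $N$--admissible, then $\Phi_sa$ has a representative with $C^j$ norm at most $N^{C_j}$.

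(ii) Let $a,a'$ be $N$--small on tori with sides in $[4N^{40},N^m]$, and let $a=a'$ on $B_{N^{40}}$. Let $0=t_0<t_1<\dots<t_k\leq N^{1/2}$ have gaps at least $N^{-2}$. Then the processes $\fa,\fa'$ can be coupled so that w.o.p.\ the following holds for all $i\geq1$ and all such $s$. The classes $\Phi_s\fa_{t_i}$ and $\Phi_s\fa'_{t_i}$ have representatives as in (i) which differ by at most $e^{-N}$ in $C^j(B_N)$.
\end{proposition}

\begin{proof}
(i) Put $T=N^{-2-8\kappa}$. By Proposition \ref{step}, $|\F_ta|\lesssim N$ for $T/2\leq t\leq T$. By interior regularity $|\partial^i\F_Ta|\lesssim NT^{-i/2}$. By (\ref{energy}) with exponential weights, the energy in any unit ball is therefore $O(N^{4+8\kappa})$ at all flow times in $[T,s_0]$.

Pass to $N^5$--units, in which $\F_Ta$ is $o(1)$ in $C^{11}$. Suppose that $\cv{\cdot}$ reached $c_0$ before the flow time $s_0$. By (B1) there would be a point with $|F|\geq c_0/2$ at a time when $|\nabla F|\leq c_0$. Its neighbourhood would carry energy at least $cN^5$ in the original units, which is impossible. So the flow from $T$ to $s$ is realized by a noiseless run at scale $N^5$, with $b=0$, which has at most $N^{11}$ steps and does not stop. Smoothing during the last step gives (i).

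(ii) Use the same noise on $B_{N^{40}}$, and make two runs with the same steps, having the $t_i$ among the end points. From each $t_i$ continue both with one noiseless step and a noiseless run, as in (i). We choose the gauge transformations so that they agree on a shrinking ball.

Suppose that after a step the two fields differ by at most $e^{-N^2}$ on a ball. In the units of the run, $Z^+-Z'^+$ equals $b'^+-b^+$ there, up to this error. By Proposition \ref{step}, (\ref{det}) and interpolation between $C^\eta$ and $C^{11}$, it is $o(1)$ in $C^{10}$ on a slightly smaller ball. Take $g$ for $Z^+$ from Lemma \ref{gauge}(i). Then $g\cdot Z'^+$ has $C^{10}$ norm at most $M_1+1$ on that ball. So Lemma \ref{gauge}(ii) supplies $g'$ for the second run, equal to $g$ after a further loss of radius $10$. A common gauge transformation does not change the pointwise distance between the fields.

Apply Lemma \ref{local} with $n=N^{12}$ at each of the at most $2N^{11}$ steps. The difference never exceeds $(2N^5)^{2N^{11}}e^{-N^{12}}\leq e^{-N^2}$, and the total loss of radius is at most $N^{36}$. Proposition \ref{decay} allows any adapted gauges, so w.o.p.\ neither run stops. Interpolation with the bounds of (i) for higher derivatives completes the proof.
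\end{proof}

Let $\phi:[0,\infty)\to[0,1]$ be $1$--Lipschitz, and put
$$
f(a)=\phi\big(|\nabla^jF(\Phi_sa)(0)|\big),\qquad\Theta_L(t)=\sup_{a\in\St}\PP_tf(a),
$$
where the supremum is over fields on $\T_L$. By the Markov property $\Theta_L$ is non--increasing.

\begin{proposition}\label{reduce}
Fix $j,s_0,t_0$. If $2N^{-2}\leq s\leq s_0$, then uniformly in $\phi$ and $s$,
$$
\sup_{L\geq1}\Theta_L(t_0)\leq\sup_{1\leq L\leq N^{130}}\Theta_L(t_0/2)+O(N^{-\infty}).
$$
\end{proposition}

\begin{proof}
Put $N_i=2^iN$ and $L_i=N_i^{130}$, and let $L_i\leq L\leq L_{i+1}$. Given an $N_i$--admissible field on $\T_L$, cut it off outside $B_{N_i^{120}}$ and move it to $\T_{L_i}$. Both fields are $N_i^3$--small. So by Proposition \ref{compare} at scale $N_i^3$, the values of $\PP_tf$ at them differ by $O(N_i^{-\infty})$ for $t_0/2\leq t\leq t_0$. Corollary \ref{down}, applied to $\PP_tf$, gives
$$
\Theta_L(t+2/N_i)\leq\Theta_{L_i}(t)+O(N_i^{-\infty}).
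$$
Use this to pass from $L$ to $L_i$, then to $L_{i-1}$, and so on down to $L_0$. The time lost is at most $\sum_i2/N_i\leq t_0/2$ for large $N$, and the errors add up to $O(N^{-\infty})$.
\end{proof}

\subsection{Proof of the main statement}

Non--explosion is part of Corollary \ref{down}. By translation we may take $x=0$. Put $Y_s=s^{(3+2j)/4}|\nabla^jF(\Phi_s\fa_t)(0)|$. Corollary \ref{down} and Propositions \ref{compare}(i) and \ref{reduce} give, with a new constant $C_j$,
\begin{equation}\label{far}
\mathbb P\big(|\nabla^jF(\Phi_s\fa_t)(0)|>N^{C_j}\big)=O(N^{-\infty})\qquad\text{for all }N\geq(2/s)^{1/2},
\end{equation}
uniformly in $L$, in $t\geq t_0$ and in the initial condition. This proves (\ref{mom}) for $s$ bounded below.

Let $s$ be small, and suppose first that $L\leq s^{-100}$ and $t\geq t_0/2$. Put $N_1=s^{-1/100}$ and $T_1=N_1^{-2-8\kappa}$. We use Corollary \ref{down} at scale $N_1$ up to time $t-T_1$, and then make one step. Up to probability $O(s^\infty)$, the orbit $\fa_t$ is then represented by
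$$
a=\Psi(T_1)+v,\qquad\|v\|_{C^{-\kappa}}\lesssim N_1 .
$$
Define $N$ by $s=N^{-2-8\kappa}$. By Lemma \ref{rough}, w.o.p.\ $a$ is $N$--small. By Proposition \ref{step}, for $s/2\leq s'\leq s$ we have $\F_{s'}a=P_{s'}a+O(s^{-1/8})$ and $|\F_{s'}a|\lesssim s^{-1/4-2\kappa}$. By interior regularity each derivative costs a factor $s^{-1/2}$ in both bounds. Hence w.o.p.
\begin{equation}\label{gauss}
Y_s=|G_s|+O(s^{1/8}),\qquad G_s=s^{(3+2j)/4}\,\partial^jdP_s\Psi(T_1)(0).
\end{equation}
The vector $G_s$ is centred Gaussian. As $s\to0$ its covariance converges, uniformly in $L\geq1$, to that of $G=\partial^jdP_1\Psi_\infty(0)$, where $\Psi_\infty$ is the free field on $\R^3$ with covariance $(-2\Delta)^{-1}$. For $j=0$,
$$
\E|G|^2=\dim\kk\int_{\R^3}\frac{2|p|^2e^{-2|p|^2}}{2|p|^2}\,\frac{dp}{(2\pi)^3}=\frac{\dim\kk}{(8\pi)^{3/2}} .
$$

Now apply Proposition \ref{reduce} with $N=(2/s)^{1/2}$. From (\ref{gauss}) we obtain for all $L\geq1$ and $t\geq t_0$ that
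$$
\mathbb P(Y_s>\lambda)\leq Ce^{-c\lambda^2}+O(s^\infty),\qquad\lambda>0 .
$$
Together with (\ref{far}), which covers $\lambda$ larger than a power of $1/s$, this proves (\ref{mom}). Using the proposition for both $\phi$ and $1-\phi$, we also get $\E\phi(Y_s)\to\E\phi(|G|)$ uniformly. By (\ref{mom}) the second moments converge as well, which is (\ref{free}). \qed

\section{The infinite volume limit}\label{lim}

In this section we introduce a space of gauge orbits over $\R^3$ and prove convergence in it, first for the dynamic and then for the invariant measures.

\subsection{The space of gauge orbits over $\R^3$}

The radial gauge identifies gauge classes of smooth connections on $\R^3$ with the quotient of $\{A:x_iA_i(x)=0\}$ by the compact group $\mathtt K$. With the $C^\infty_{loc}$ topology this is a Polish space $\mathcal O$. Following Cao and Chatterjee \cite{CC}, let $\X\subset C((0,\infty),\mathcal O)$ consist of the paths of classes of smooth solutions of the Yang--Mills flow, with the topology of locally uniform convergence. Every orbit $a$ over a torus defines a point $(\Phi_sa)_{s>0}$ of $\X$, which determines $a$ as a periodic field up to gauge equivalence on $\R^3$. The regularized Wilson loops and the functions $|\nabla^jF(\Phi_sa)(x)|$ are continuous on $\X$.

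Consider a set of flows along which all $|\nabla^jF|$ are bounded locally uniformly in $(s,x)$. Put them in radial gauge at $s=1$ and integrate the flow equation in $s$. By the Arzel\`a--Ascoli theorem the set is relatively compact. In particular $\X$ is closed, hence Polish.

\begin{lemma}\label{tight}
A family of laws on $\X$ which satisfies (\ref{mom}) with common constants is tight. Its limit points satisfy (\ref{mom}). They satisfy (\ref{free}) if it holds uniformly on the family.
\end{lemma}

\begin{proof}
The derivatives of $|\nabla^jF|^2$ in $(s,x)$ are bounded by polynomials in the $|\nabla^iF|$. So (\ref{mom}) and Sobolev's inequality bound the moments of the local suprema of all $|\nabla^jF|$. This gives tightness. The moments pass to the limit by uniform integrability.
\end{proof}

\subsection{Convergence of the dynamic}

\begin{theorem}\label{dyn}
Let $a$ be a bounded $\kk$--valued $1$--form on $\R^3$. Let $a_L$ be uniformly bounded forms on $\T_L$ which equal $a$ on $B_{L/4}$. As $L\to\infty$, the processes started at $a_L$ converge in finite dimensional distributions to an $\X$--valued process $(\fa_t)_{t>0}$. Its law depends only on $a$, is covariant under all Euclidean motions, and satisfies (\ref{mom}) and (\ref{free}).

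For $a=0$ the measures $T^{-1}\int_1^{T+1}{\rm Law}(\fa_t)\,dt$ have limit points as $T\to\infty$. Each of them is Euclidean invariant and satisfies (\ref{mom}) and (\ref{free}).
\end{theorem}

\begin{proof}
Let $L\leq L'\leq2L$ and $N=L^{1/50}$. For large $L$ the forms $a_L$ and $a_{L'}$ are $N$--small and agree on $B_{N^{40}}$. Consider a bounded function of finitely many classes $\Phi_s\fa_t$ which is Lipschitz for a $C^j$ seminorm on a ball, in the radial gauge. By Proposition \ref{compare} its expectations on the two tori differ by $O(L^{-\infty})$. This is summable over dyadic $L$, so the expectations converge. Such functions determine the law, and tightness follows from Theorem \ref{main} and Lemma \ref{tight}.

The comparison allows any two choices of $a_L$ and any two orientations of the tori. So the limit does not depend on them. Since (\ref{Lang}) is covariant in law under Euclidean motions, so is the limit. The last assertion follows from Lemma \ref{tight}.
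\end{proof}

\subsection{Convergence of the invariant measures}

We first check that the measures on tori are well defined. The proof uses a shift of the noise, in the spirit of \cite{HM}.

\begin{lemma}\label{inv}
For every $L\geq1$ the transition function $\PP_t$ has a unique invariant probability measure $\mu_L$.
\end{lemma}

\begin{proof}
Fix a large $N$ and let $a$ be $N$--admissible. Run $A_0$ and $A_a$ with the same noise for one step of length $T$. By the proof of Proposition \ref{step}, w.o.p.\ $a_1=A_0(T)$ is $N^3$--small and $v=A_a(T)-a_1$ satisfies $|v|\leq N^3$. Condition on $a_1$ and $v$, and consider a step of length $T'$ at scale $N^3$. The contraction (\ref{fix}) uses only the supremum norm of $Z$, so it applies to both $a_1$ and $a_1+v$.

Let $\bA$ be the solution from $a_1$. Let $\chi(t)$ be a fixed smooth function of $t/T'$, equal to $1$ near $0$ and to $0$ near $T'$. By (\ref{contr}) and (\ref{half}), w.o.p.\ the equation
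$$
\bD=P_tv+\G\big(\NN'(\bA+\chi\bD,\bA)\bD\big)
$$
has a solution of norm $O(N^3)$. Its reconstruction $D$ is an adapted function, as a limit of solutions of the mollified equations. For $\rho>0$ the renormalization theorem of \cite{BCCH} applies to $\bA+\chi\bD$. It shows that $A_{a_1}+\chi D$ solves (\ref{Lang}) with the extra forcing $h=\chi'D$. This solution starts at $a_1+v$ and ends at $A_{a_1}(T')$.

The forcing adds to (\ref{fix}) a term of norm $N^{3+o(1)}$, which is continuous in $h\in L_\infty$. So the contraction persists, and in the limit $\rho\to0$ we find that $A_{a_1}+\chi D$ is $A_{a_1+v}$ driven by $\xi+h$. We truncate $h$ at a deterministic level which it does not reach on our event. Girsanov's theorem and the Cauchy--Schwarz inequality then give, for every measurable set $E$ of orbits,
$$
\PP_{T+T'}(0,E)\leq C(N,L)\,\PP_{T+T'}(a,E)^{1/2}+\tfrac14 .
$$
By Corollary \ref{down} there is thus $c>0$ such that $\PP_{T+T'}(0,E)\geq\frac12$ implies $\PP_1(a,E)\geq c$ for all $a\in\St$. This applies either to $E$ or to its complement. So $\PP_1$ contracts total variation by the factor $1-c$, and its unique fixed point is $\mu_L$.
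\end{proof}

\begin{theorem}\label{meas}
The measures $\mu_L$, $L\geq1$, are tight on $\X$. Every limit point $\mu$ as $L\to\infty$ is a translation invariant probability measure, and for all $j\geq0$, $p\geq1$ and $x\in\R^3$,
\begin{gather*}
\int|\nabla^jF(\Phi_sa)(x)|^p\,d\mu(a)\leq C_{j,p}\,s^{-p(3+2j)/4},\qquad0<s\leq1,\\
\lim_{s\to0}\,(8\pi s)^{3/2}\int|F(\Phi_sa)(x)|^2\,d\mu(a)=\dim\kk .
\end{gather*}
Along the corresponding sequence of tori, all joint moments of regularized Wilson loops and of the functions $|\nabla^jF(\Phi_sa)(x)|$ converge to those of $\mu$.
\end{theorem}

\begin{proof}
Since $\mu_L=\mu_L\PP_1$, Theorem \ref{main} shows that (\ref{mom}) and (\ref{free}) hold for $\mu_L$ uniformly in $L$. By uniqueness $\mu_L$ is translation invariant. The assertions follow from Lemma \ref{tight} and uniform integrability.
\end{proof}

\end{document}
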